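\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{facts}[thm]{Facts}
\newtheorem*{thmA}{Theorem~\ref{main}}
\newtheorem*{thmB}{Theorem~\ref{hensel}}
\newtheorem*{thmC}{Theorem~\ref{regular}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\La}{\Lambda}
\newcommand{\us}{\underline{s}}
\newcommand{\inc}{\subseteq}
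\newcommand{\sm}{\smallsetminus}
\newcommand{\tor}[2]{#1\overline{[#2]}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Toric Rings and the Bass-Quillen Conjecture in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary. 13C10, 13H05, 13J15, 14M25, 19A13.}
\keywords{Bass-Quillen conjecture, Henselian ring, projective module, ramified regular local ring, semistable reduction, Serre's problem, $t$-monomial, toric ring.}

\begin{abstract}
We prove that finitely generated projective modules are free over every normal toric ring in which one monomial has been replaced by a prime element of the base principal ideal domain. We deduce the Bass-Quillen conjecture for a class of ramified regular local rings of arbitrary dimension: the Henselian ones in which the residual characteristic $p$ is a unit times a monomial in a regular system of parameters, with some exponent prime to $p$.
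\end{abstract}

\maketitle

\section{Introduction}

In 1976, Quillen \cite{Qu76} and Suslin \cite{Su76} solved Serre's problem by showing that finitely generated projective modules over a polynomial ring over a principal ideal domain are free. Their theorem suggests two generalizations. Anderson \cite{An78} conjectured that the polynomial ring may be replaced by any normal ring generated by monomials, and this was proved by Gubeladze \cite{Gu88}. The {\it Bass-Quillen conjecture} \cite{Ba73,Qu76} predicts that the principal ideal domain may be replaced by any regular local ring $R$.

The latter conjecture is known when $\dim R\le 2$ (see \cite{Lam06}), and Rao \cite{Rao88} proved the case of one variable when $\dim R=3$ and $6$ is a unit. In arbitrary dimension, the case of power series rings (see \cite{LL77}) was followed by the work of Lindel \cite{Li81} and Popescu \cite{Po89}, whose method applies when $R$ is geometrically regular over a field or a discrete valuation ring. The remaining rings are ramified: they have mixed characteristic $p$, and $p$ lies in the square of the maximal ideal. For these the conjecture is open, even when $R$ is complete; see the survey \cite{Ce22}. Two other conjectures about regular rings, those of Lyubeznik and Gersten, have recently been found to fail in the ramified case \cite{Ma26,OAI26}.

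Hochster and Strahan \cite{HS26} develop Stanley-Reisner theory in mixed characteristic by treating a uniformizing parameter $t$ as one of the variables, so that arguments about monomials become arguments about {\it $t$-monomials}. Here we apply that idea to projective modules.

Throughout, $D$ is a principal ideal domain (PID), $t\in D$ is a nonzero prime element, and $K=D/tD$. When $D$ is a discrete valuation ring (DVR) we write $V$ instead. Let $\La$ be a lattice with a distinguished primitive vector $e$. To a rational polyhedral cone $C$ containing $e$ we attach the {\it $t$-toric ring} $\tor DC$, obtained from the monoid algebra $D[C\cap\La]$ by setting the monomial with exponent $e$ equal to $t$. For $D=V$ these are the coordinate rings of the affine toric schemes of \cite[Ch.\,IV,\,\S3]{KKMS73}. Although $\tor DC$ is a hypersurface in $D[C\cap \La]$, projective modules over a hypersurface need not lift, so Gubeladze's theorem does not apply to it directly.

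In \S\ref{sec-bg} we collect the classical results that we use, and the basic properties of $t$-toric rings. In \S\ref{sec-horrocks} we prove two versions of Horrocks' theorem for these rings. We solve Serre's problem for them in \S\ref{sec-serre}, and turn to the Bass-Quillen conjecture in \S\ref{sec-bq}. Our principal results are the following.

\begin{thmA}
For every rational polyhedral cone $C$ containing $e$, every finitely generated projective $\tor DC$-module is free.
\end{thmA}

\begin{thmB}
Let $T=\tor VC$, where $V$ is a DVR and $e$ is in the interior of $C$. Let $R$ be a Henselian local ring that is a filtered colimit of smooth $T$-algebras. Then for every $k$, every finitely generated projective $R[s_1,\ldots,s_k]$-module is free.
\end{thmB}

\begin{thmC}
The Bass-Quillen conjecture holds for the following regular local rings, and for all their localizations.
\begin{enumerate}[label=(\arabic*)]
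\item Every Henselian regular local ring of mixed characteristic $p$ in which $p=ux_1^{a_1}\cdots x_r^{a_r}$, where $u$ is a unit, $x_1,\ldots,x_r$ is part of a regular system of parameters, and some $a_i$ is prime to $p$.
\item $V[[x_1,\ldots,x_n]]/(x_1^{a_1}\cdots x_n^{a_n}-t)$, where $V$ is a complete DVR and the $a_i\in\N$ are not all zero.
\end{enumerate}
\end{thmC}

Our running example is $V[x_1,\ldots,x_r]/(x_1\cdots x_r-t)$, the local model for semistable reduction. In mixed characteristic and for $r\ge2$, its completion at the origin is not geometrically regular over any DVR that it dominates. To our knowledge, the Bass-Quillen conjecture was not known for this completion for any $r\ge4$. We do not prove the full conjecture; Remark~\ref{limits} explains where our hypotheses enter.

The plan of the proof of Theorem~\ref{main} is Gubeladze's: one replaces $C$ by smaller and smaller cones, using Milnor patching and removing pyramids. Accounts of his method may be found in \cite{Sw92} and \cite[Ch.\,8]{BG09}, and we also use his theorem itself. Three things are different here. Every cone must contain $e$, and when $e$ is an interior point the ring has no nontrivial $\N$-grading by exponents. A cone that contains a line need not give a Laurent polynomial ring. Finally, a small cone around $e$ need not give a subring of a polynomial subring of $\tor DC$, so the process has to end in another way. We end it by cutting along a hyperplane through $e$, which Theorem~\ref{trunc} permits. In \S\ref{sec-bq} we adapt Lindel's method of \'etale neighborhoods.

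All rings are commutative. From now on, projective modules are understood to be finitely generated and cones to be rational and polyhedral. We write $\R_+$ for the nonnegative real numbers and $\us$ for a finite list of indeterminates.

\section{Background}\label{sec-bg}

\subsection{Extended modules}

\begin{defn}
A projective $A$-module is {\it extended} from a subring $A_0$ if it is isomorphic to $A\otimes_{A_0}P_0$ for a projective $A_0$-module $P_0$. A ring $A$ {\it has} (BQ) if, for every $\us$, every projective $A[\us]$-module is extended from $A$. For local $A$, this says that all these modules are free.
\end{defn}

\begin{facts}\label{facts}
Let $A$ be a ring.
\begin{enumerate}[label=(\alph*)]
\item {\rm(Quillen \cite{Qu76}.)} A projective $A[\us]$-module $P$ is extended from $A$ if $P_\m$ is extended from $A_\m$ for every maximal ideal $\m$ of $A$.
\item {\rm(Roitman \cite{Ro79}.)} If $A$ has {\rm(BQ)}, so does every localization of $A$.
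\item {\rm(Lindel \cite{Li81}.)} Smooth algebras over a field have {\rm(BQ)}.
\item Property {\rm(BQ)} passes to filtered colimits and to retracts.
\item {\rm(Milnor \cite[\S2]{Mi71}.)} Let $\fa$ be an ideal of $A$ contained in a subring $A_0$. If $P$ is a projective $A$-module and $P/\fa P$ is free over $A/\fa$, then $P$ is extended from $A_0$.
\item {\rm(Serre.)} If $A$ is Noetherian of dimension at most one, a projective $A$-module $P$ of rank $r$ with $\bigwedge^rP\cong A$ is free.
\item If $A$ is Artinian, or if $A_{\rm red}$ is a Euclidean domain, then $\SL_r(A)$ is generated by elementary matrices.
\end{enumerate}
\end{facts}

Part (d) follows by representing projective modules by idempotent matrices, (f) is a case of Serre's splitting theorem, and (g) is Gaussian elimination. A general reference is \cite{Lam06}.

\subsection{Toric rings}
Let $\La$ be a free abelian group of finite rank. For a cone $C\inc\La_\R$, the monoid algebra $D[C\cap\La]$ has basis $\{X^a: a\in C\cap\La\}$. The cone is {\it pointed} if it contains no line.

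\begin{thm}[\cite{Gu88}]\label{gub}
If $E$ is a PID or a field and $C$ is a cone, every projective $E[C\cap\La]$-module is free.
\end{thm}

We need the following known consequence for the analogues of Stanley-Reisner rings (cf.\ \cite{Sw92}).

\begin{cor}\label{facering}
Let $C$ be a pointed cone, and let $\Phi$ be a nonempty set of faces of $C$, closed under passing to faces. Let $K[\Phi]$ be the quotient of $K[C\cap\La]$ by all $X^a$ such that $a$ is in no member of $\Phi$. Then every projective $K[\Phi]$-module $P$ is free.
\end{cor}
\begin{proof}
Use induction on $|\Phi|$. If $|\Phi|=1$ the ring is $K$. Otherwise let $G\in\Phi$ be maximal. The monomials with exponent in the relative interior of $G$ span an ideal $\fa$ of $K[\Phi]$, with quotient $K[\Phi\sm\{G\}]$. By induction and Facts~\ref{facts}(e), $P$ is extended from $K+\fa$. This ring is a directed union of rings $K[G'\cap\La]$ for cones $G'$, so Theorem~\ref{gub} applies.
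\end{proof}

\subsection{\texorpdfstring{$t$}{t}-monomials and \texorpdfstring{$t$}{t}-toric rings}
Fix a primitive vector $e\in\La$ and a splitting $\La=\Z e\oplus\Z^n$.

\begin{defn}
As in \cite{HS26}, but allowing negative exponents, the {\it $t$-monomial} with exponent $a=(a_0,\ldots,a_n)\in\La$ is
\[
\chi^a:=t^{a_0}x_1^{a_1}\cdots x_n^{a_n}\in U:=D[1/t][x_1^{\pm1},\ldots,x_n^{\pm1}].
\]
Thus $\chi^e=t$. For a cone $C$ containing $e$, the {\it $t$-toric ring} $\tor DC$ is the $D$-span of the $\chi^a$ with $a\in C\cap\La$.
\end{defn}

\begin{prop}\label{basics}
Let $C$, $C_1$, $C_2$ be cones containing $e$, and put $T=\tor DC$.
\begin{enumerate}[label=(\alph*)]
\item $T\cong D[C\cap\La]/(X^e-t)$. In particular, $T$ is a finitely generated $D$-algebra and does not depend on the splitting.
\item $\tor D{C_1}\cap\tor D{C_2}=\tor D{C_1\cap C_2}$. If $C=C_1\cup C_2$, then $T=\tor D{C_1}+\tor D{C_2}$.
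\item If $v\in C\cap\La$, then $T[1/\chi^v]=\tor D{C+\R v}$.
\item If $e\in I\inc C\cap\La$, then $T/(\chi^a:a\in I)\cong K[C\cap\La]/(X^a:a\in I)$.
\item $T$ is a normal domain, and every projective $T$-module of rank one is free.
\end{enumerate}
\end{prop}
\begin{proof}
Use the $\Z^n$-grading. For $b\in\Z^n$, the set of $j$ with $(j,b)\in C$ is empty, or an interval $[j_0,\infty)$, or all of $\Z$. The degree $b$ component of $T$ is correspondingly $0$, $Dt^{j_0}x^b$, or $D[1/t]x^b$. Parts (a) and (b) can now be checked one degree at a time, and finite generation is Gordan's lemma. Part (c) holds because $(C+\R v)\cap\La=(C\cap\La)+\Z v$, and (d) follows from (a).

For (e), we may replace $\La$ by its intersection with the span of $C$, so that $T$ and $U$ have the same fraction field. The cone $C$ is defined by finitely many inequalities $\phi\ge0$ with $\phi:\La\to\Z$ linear, and $\phi(e)\ge0$ for each of them. The formula
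$w_\phi\big(\sum c_bx^b\big)=\min\{\phi(\ord_tc_b,\,b):c_b\ne0\}$
defines a valuation of the fraction field, say with valuation ring $O_\phi$. We have $T=U\cap\bigcap_\phi O_\phi$, so $T$ is normal.

Let $J$ be an invertible fractional ideal. Since $U$ is factorial, we may scale $J$ so that $JU=U$. Flatness of $J$ gives $J=U\cap\bigcap_\phi JO_\phi$, and therefore $J$ is generated by $t$-monomials. The same is true of $J^{-1}$. The $t$-monomials of $T$ that are not units generate a proper ideal: use (d) if $-e\notin C$, and note that $T$ is a monoid algebra over $D[1/t]$ otherwise. Since $JJ^{-1}=T$, there are $t$-monomials $f\in J$ and $f'\in J^{-1}$ whose product is a unit. Then $J=fT$.
\end{proof}

We shall twice need to move some invertible $t$-monomials into the coefficient ring. This requires extracting a root.

\begin{lemma}\label{change}
Suppose that $\La=\La_0\oplus\La'$ with $\La_0\inc C$ and $e\notin\La_0$. Write $e=w+ge'$ with $w\in\La_0$, $g\ge1$, and $e'\in\La'$ primitive, and put $C'=C\cap\La'_\R$. Let $E$ be a $D[\La_0]$-algebra and let $E'=E[t']/(X^wt'^g-t)$. If $E'$ is a PID in which $t'$ is a nonzero prime, then
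\[
E\otimes_{D[\La_0]}\tor DC\cong\tor{E'}{C'},
\]
where the right side is formed using $e'$ and $t'$. If $E$ is a DVR with uniformizer $t$, then $E'$ is a DVR with uniformizer $t'$.
\end{lemma}
\begin{proof}
We have $C\cap\La=\La_0\oplus(C'\cap\La')$. By Proposition~\ref{basics}(a), both sides equal $E[C'\cap\La']/(X^wX^{ge'}-t)$. In the last statement, $E'$ is an Eisenstein extension of $E$.
\end{proof}

\begin{examp}\label{running}
Let $\La=\Z^r$, $C=\R_+^r$, and $e=(1,\ldots,1)$. Then $\tor VC$ is the regular ring
$T_r:=V[x_1,\ldots,x_r]/(x_1\cdots x_r-t)$.
Inverting $t$ gives a Laurent polynomial ring over a field, while $T_r/tT_r$ is the Stanley-Reisner ring over $K$ of the boundary of a simplex with $r$ vertices.
\end{examp}

\section{Horrocks' theorem}\label{sec-horrocks}

Horrocks \cite{Ho64} proved that if $A$ is local, a projective $A[s]$-module is free as soon as it becomes free after a monic polynomial is inverted. In this section we obtain two statements of this kind in which a $t$-monomial takes the place of $s$.

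\subsection{Background: Roberts' argument}
The next lemma is a variant of Roberts' proof of Horrocks' theorem \cite[Ch.\,IV,\,\S4]{Lam06}. We include the proof because we need a basis that is common to two modules.

\begin{lemma}\label{roberts}
Let $A$ and $O$ be subrings of a domain $\Omega$, and put $A'=A\cap O$. Let $S\inc A$ be a multiplicative system such that $\Omega=S^{-1}A=A+O$ and $A/fA$ is a finitely generated $A'$-module for all $f\in S$. Let $P$ be a projective $A$-module of rank $r\ge1$ such that $\bigwedge^rP$ and $S^{-1}P$ are free. Let $\p$ be a maximal ideal of $A'$ such that
\begin{enumerate}[label=(\roman*)]
\item $A/\p A$ is Noetherian of dimension at most one, and
\item $\Omega/\p\Omega\ne0$, and $\SL_r(\Omega/\p\Omega)$ is generated by elementary matrices.
\end{enumerate}
Then there are an $\Omega$-basis of $S^{-1}P$, with $O$-span $F$, an element $h\in A'\sm\p$, and elements $z_1,\ldots,z_r$ that form both an $A_h$-basis of $P_h$ and an $O_h$-basis of $F_h$.
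\end{lemma}
\begin{proof}
Let $\omega$ generate $\bigwedge^rP$. By (i) and Facts~\ref{facts}(f), there are $p_1,\ldots,p_r\in P$ whose images form a basis of $P/\p P$ with exterior product the image of $\omega$. Choose a basis $u_1,\ldots,u_r$ of $S^{-1}P$ with exterior product $\omega$. Modulo $\p$, these two bases differ by a matrix in $\SL_r(\Omega/\p\Omega)$, which lifts to $\SL_r(\Omega)$ by (ii). We may therefore assume that $p_i-u_i\in\p S^{-1}P$ for all $i$.

Put $F=\sum Ou_i$ and consider the $A'$-module $H=S^{-1}P/(P+F)$. Choose $f\in S$ with all $fu_i\in P$. Then $H$ is a quotient of $(\Omega/(fA+O))^r$, hence of $(A/fA)^r$, so it is finitely generated. Moreover
\[
S^{-1}P=\textstyle\sum(A+O)u_i\inc P+F+\p S^{-1}P,
\]
so that $H=\p H$. By Nakayama's lemma, $H_h=0$ for some $h\in A'\sm\p$. Thus $p_i-u_i=a_i+b_i$ with $a_i\in\p P_h$ and $b_i\in\p F_h$. Put
\[
z_i=p_i-a_i=u_i+b_i\in P_h\cap F_h.
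\]
Then $z_1\wedge\cdots\wedge z_r=c\,\omega$, where $c\in A_h$ and $c\in1+\p O_h$. Hence $c\in A'_h$, and $c\notin\p A'_h$ because $\Omega_h/\p\Omega_h=\Omega/\p\Omega\ne0$. Replacing $h$ by a multiple outside $\p$, we make $c$ a unit. The $z_i$ are then a basis of both modules.
\end{proof}

\subsection{Inverting a monic polynomial}

\begin{prop}\label{monic}
Let $\delta:\La\to\Z$ be linear, let $B$ be a cone containing $e$ on which $\delta$ vanishes, and let $m\in\La$ satisfy $\delta(m)>0$. Put $A=\tor D{B+\R_+m}$ and $y=\chi^m$. If $P$ is a projective $A$-module and $P_f$ is free for some monic $f\in D[y]$, then $P$ is extended from $\tor DB$.
\end{prop}
\begin{proof}
Since $\delta(e)=0$, the form $\delta$ defines an $\N$-grading of $A$ with $A_0=\tor DB$. The subring $A_0[y]$ is a polynomial ring. It contains a power of every $t$-monomial of $A$, so $A$ is module-finite over it. Let $S$ be the set of monic polynomials in $A_0[y]$, let $\Omega=S^{-1}A$, and let
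\[
O=\{a/g: a\in A,\ g\in S,\ \deg a\le\deg g\},
\]
where $\deg$ is the largest degree of a nonzero homogeneous component. This is a ring, and $A\cap O=A_0$. A homogeneous element of degree at least $j\delta(m)$ is divisible by $y^j$ in $A$. We may therefore divide by elements of $S$ with remainder, which gives $\Omega=A+O$. For $g\in S$, the module $A/gA$ is finite over $A_0$.

Let $\p$ be a maximal ideal of $A_0$, with residue field $\kappa$. Then $A/\p A$ is finite over $\kappa[y]$. The ring $\Omega/\p\Omega$ is finite over $\kappa(y)$, and is nonzero by lying over. By Proposition~\ref{basics}(e) and Lemma~\ref{roberts}, $P_h$ is free for some $h\in A_0\sm\p$.

We finish with the Swan-Weibel homotopy. Let $\eta:A\to A[s]$ be the $A_0$-algebra map sending a homogeneous element $a$ to $as^{\deg a}$. The base change $\eta^*P$ is free over $A_h[s]$ for each of the elements $h$ just found, so it is extended from $A$ by Facts~\ref{facts}(a). Its specializations at $s=1$ and $s=0$ are thus isomorphic. The first is $P$ and the second is extended from $A_0$.
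\end{proof}

\subsection{Truncating a cone}

\begin{thm}\label{trunc}
Let $N$ be a pointed cone containing $e$, whose extreme rays have primitive generators $m,v_1,\ldots,v_k$. Let $\delta:\La\to\Z$ be linear, with
\[
\delta(m)>0,\qquad\delta(v_i)<0\text{ for all }i,\qquad\delta(e)\le0.
\]
Put $M=N\cap\{\delta\le0\}$. If $P$ is a projective $\tor DN$-module and $P[1/\chi^m]$ is free, then $P$ is extended from $\tor DM$.
\end{thm}
\begin{proof}
Let $B=N\cap\{\delta=0\}$. Every element of $N$ has the form $\alpha m+z$ with $\alpha\ge0$ and $z\in\sum\R_+v_i$, and a nonnegative multiple of $m$ can be added to $z$ to reach $B$. It follows that
\[
N=M+\R_+m,\qquad N+\R m=B+\R m,\qquad(N+\R m)\cap\{\delta\ge0\}=B+\R_+m\inc N.
\]
Thus the cone $N^-=(N+\R m)\cap\{\delta\le0\}$, which contains $e$, satisfies $N\cup N^-=N+\R m$ and $N\cap N^-=M$. Put
\[
y=\chi^m,\qquad A=\tor DN,\qquad O=\tor D{N^-},\qquad A'=\tor DM,\qquad\Omega=A[1/y].
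\]
By Proposition~\ref{basics}, $\Omega=A+O$ and $A'=A\cap O$. Since $N=M+\R_+m$, the ring $A$ is module-finite over $A'[y]$. Hence each $A/y^jA$ is finite over $A'$.

Let $\p\subset A'$ be generated by the $\chi^a$ with $0\ne a\in M\cap\La$. It contains $t$, and $A'/\p=K$. The ring $A/\p A$ is finite over $K[y]$. We claim that $(\Omega/\p\Omega)_{\rm red}=K[y^{\pm1}]$. By Proposition~\ref{basics}(d), it is enough to see which $t$-monomials of $\Omega$ are nilpotent modulo $\p\Omega$. Those with exponent outside $\R m$ are, because $N+\R m=B+\R m$ and $B\inc M$. No power of $y$ is in $\p\Omega$. Indeed, otherwise $a+a'\in\R m$ for some $0\ne a\in M$ and $a'\in N$. As $\R_+m$ is an extreme ray of the pointed cone $N$, this would force $a\in\R_+m$, which is impossible.

Lemma~\ref{roberts} now applies with $S=\{y^j\}$, and provides $F$, $h$, and $z_1,\ldots,z_r$. Consider the $A'$-module
\[
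P'=P\cap F.
\]
We show that $P'$ is finitely generated and projective, and that $A\otimes_{A'}P'\to P$ is an isomorphism. Let $v$ range over the primitive generators of the extreme rays of $M$. The $\chi^v$ generate an ideal with radical $\p$, so together with $h$ they generate the unit ideal. It suffices to check our assertions after inverting each of these elements. Localization commutes with finite intersections; a subscript $v$ will mean that $\chi^v$ has been inverted.

Case 1: we invert $h$. Then $P'_h=\bigoplus(A_h\cap O_h)z_i=\bigoplus A'_hz_i$, and the assertions are clear.

Case 2: $\delta(v)<0$. Adding a large multiple of $v$ to any vector makes $\delta$ negative. Hence $A'_v=A_v$ and $O_v=\Omega_v$. The second equality gives $F_v\supseteq P_v$, so $P'_v=P_v$.

Case 3: $\delta(v)=0$. Write $v=\alpha m+z$ as above. Since every $\delta(v_i)$ is strictly negative and $v\neq 0$, we must have $\alpha>0$. Hence $-m\in N+\R v$, so that $A_v=\Omega_v$ and $A'_v=O_v$. Now $P_v\supseteq F_v$, so $P'_v=F_v$. This module is free over $A'_v$ on an $A_v$-basis of $P_v$.
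\end{proof}

\begin{examp}
For $T_2=V[x_1,x_2]/(x_1x_2-t)$, take $\chi^m=x_2$ and $\delta(a_1,a_2)=a_2-a_1$. Then $T_2[1/x_2]=V[x_2^{\pm1}]$ and $\tor VM=V[x_1]$, so Theorems~\ref{trunc} and~\ref{gub} show that projective $T_2$-modules are free. For $T_r$ with $r\ge3$, the form $a_r-a_1$ vanishes on $r-2$ extreme rays, and this shortcut is not available.
\end{examp}

\section{Serre's problem}\label{sec-serre}

We prove Theorem~\ref{main} by induction on the dimension of the cone, allowing $D$ and $t$ to vary. Let $(\mathrm F_n)$ be the statement that projective $\tor DC$-modules are free for all choices of $D,t,\La,e,C$ with $\dim C\le n$. Then $(\mathrm F_1)$ holds, since the ring is $D$ or $D[1/t]$.

\subsection{Cones that contain a line}
The gluing in the next proof is the device used by Swan \cite{Sw78} for Laurent polynomial rings.

\begin{prop}\label{line}
Assume $(\mathrm F_n)$. If $\dim C\le n+1$ and $C$ contains a line, then every projective $\tor DC$-module $P$ is free.
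\end{prop}
\begin{proof}
If $-e\in C$, apply Theorem~\ref{gub} over $D[1/t]$. Otherwise choose a primitive $m$ with $\R m\inc C$. Then $e\notin\R m$. Put $y=\chi^m$, and let $E$ be obtained from $D[y^{\pm1}]$ by inverting all monic $f\in D[y]$ with $f(0)=1$.

We have $\dim E\le1$. Indeed, a prime of height two in $D[y]$ that does not contain $y$ contains a prime element $\pi$ of $D$ and a monic polynomial $f_0$ with $f_0(0)\notin\pi D$. For suitable $c\in D$, the polynomial $(y+c)f_0$ is congruent modulo $\pi$ to one that we have inverted.

Apply Lemma~\ref{change} with $\La_0=\Z m$. The ring $E'$ is finite over $E$, and is a localization of the domain
\[
D_1=D[y^{\pm1}][t']/(X^wt'^g-t)=\tor D{\R m+\R_+e}.
\]
Since $D_1/t'D_1=K[y^{\pm1}]$, the element $t'$ is prime in $D_1$, and it remains prime in $E'$. The ring $D_1[1/t']$ is a Laurent polynomial ring over $D[1/t]$, so $D_1$ is factorial by Nagata's criterion. Thus $E'$ is factorial of dimension one, and is a PID. By Lemma~\ref{change} and $(\mathrm F_n)$, the module $E\otimes_{D[y^{\pm1}]}P$ is free. Hence $P_f$ is free for some monic $f\in D[y]$ with $f(0)=1$.

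Choose $\delta:\La\to\Z$ with $\delta(e)=0$ and $\delta(m)>0$. Let $B=C\cap\{\delta=0\}$ and $A=\tor D{B+\R_+m}$, so that $\tor DC=A_y$. Since $(y,f)A=A$, we may glue $P$ to a free $A_f$-module and obtain a projective $A$-module. By Proposition~\ref{monic} this module is extended from $\tor DB$, so it is free by $(\mathrm F_n)$. Therefore $P$ is free.
\end{proof}

\subsection{Shrinking a polytope}
In this subsection all polytopes, points, and affine functions are rational. If $e$ is a point of a polytope $Q$ and $0<\lambda\le1$ is rational, put $Q_\lambda=e+\lambda(Q-e)$.

\begin{defn}
A {\it chain} in $Q$ is a sequence $Q=Q^0,Q^1,\ldots,Q^k$ of possibly empty polytopes contained in $Q$, together with affine functions $\delta_0,\ldots,\delta_{k-1}$, such that $\delta_i$ is positive on at most one vertex of $Q^i$ and $Q^{i+1}\supseteq Q^i\cap\{\delta_i\le0\}$. The chain {\it retains} $e$ if $\delta_i(e)<0$ for all $i$. In that case every $Q^i$ contains $e$.
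\end{defn}

Taking $\delta_i=-1$ shows that enlarging a polytope inside $Q$ is an allowed step. Chains are essentially Gubeladze's admissible sequences, and the following is a form of his lemma on them that keeps track of $e$.

\begin{lemma}\label{chains}
Let $Q$ be a nonempty polytope.
\begin{enumerate}[label=(\arabic*)]
\item For all $e\in Q$ and all rational $0<\epsilon\le 1$, some chain in $Q$ retains $e$ and ends at $Q_\epsilon$.
\item Some chain in $Q$ ends at the empty set.
\end{enumerate}
\end{lemma}
\begin{proof}
Use induction on $\dim Q$, both parts being clear for a point.

First let $G$ be a nonempty face of $Q$ with $e\notin G$. We construct a chain in $Q$ that retains $e$ and whose last term misses $G$. Let $\psi$ be an affine function that is nonnegative on $Q$ and vanishes there exactly on $G$. By induction there is a chain $G^0,\ldots,G^k=\varnothing$ in $G$, with functions $\gamma_i$, which we extend to the ambient space. Suppose we have found $Q^i\inc Q$ with $Q^i\cap G=G^i$. For large $c$, the function $\delta_i=\gamma_i-c\psi$ is negative at $e$ and at every vertex of $Q^i$ outside $G$. The other vertices of $Q^i$ are those of $G^i$, so $\delta_i$ is positive on at most one vertex. Put
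\[
Q^{i+1}=\conv\big((Q^i\cap\{\delta_i\le0\})\cup G^{i+1}\big).
\]
Because $G$ is a face of $Q$, we have $Q^{i+1}\cap G=G^{i+1}$. In the end $Q^k\cap G=\varnothing$.

Now take the facets of $Q$ that miss $e$ one at a time. Apply the construction to the current polytope and its intersection with that facet, if this is nonempty. We reach a polytope that misses all these facets, and is therefore contained in $Q_\lambda$ for some $\lambda<1$. So there is a chain from $Q$ to $Q_\lambda$ retaining $e$. Its images under homotheties centered at $e$ lead to $Q_{\lambda^2},Q_{\lambda^3},\ldots$, which proves (1).

For (2), choose a simplex $\sigma\inc Q$ of dimension $\dim Q$, and apply (1) to a point in its relative interior. This gives a chain ending at $\sigma$. Then remove the vertices of $\sigma$ one at a time, using the barycentric coordinates as the functions $\delta_i$.
\end{proof}

\begin{notation}\label{polnot}
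Let $C$ be a pointed cone containing $e$. Choose a rational linear form that is positive on $C\sm\{0\}$ and has value $1$ at $e$, and let $\Pi\inc C$ be the polytope on which it equals $1$. Affine functions on $\Pi$ are restrictions of linear forms. For a polytope $Q$ with $e\in Q\inc\Pi$, put $T(Q)=\tor D{\R_+Q}$. Thus $T(\Pi)=\tor DC$.
\end{notation}

\begin{lemma}\label{shrink}
Every projective $T(Q)$-module $P$ is extended from $T(Q_\lambda)$ for all $\lambda<1$ sufficiently close to $1$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the set of faces of $\R_+Q$ that miss $e$, and let $I$ be the set of lattice points of $\R_+Q$ lying in no member of $\Phi$. Then $e\in I$, and the $\chi^a$ with $a\in I$ span an ideal $\fa$ of $T(Q)$. By Proposition~\ref{basics}(d), $T(Q)/\fa=K[\Phi]$. Corollary~\ref{facering} and Facts~\ref{facts}(e) show that $P$ is extended from $D+\fa$.

A point of $Q$ lies in some $Q_\lambda$ with $\lambda<1$ if and only if the smallest face containing it also contains $e$. Hence $D+\fa$ is the increasing union of the rings $T(Q_\lambda)$ for $\lambda<1$. An idempotent matrix over this union has its entries in one of them.
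\end{proof}

\begin{prop}\label{small}
Assume $(\mathrm F_n)$, and let $C$ be pointed of dimension $n+1$. Every projective $T(\Pi)$-module $P$ is extended from $T(\Pi_\epsilon)$ for every rational $0<\epsilon\le 1$.
\end{prop}
\begin{proof}
By Lemma~\ref{chains}(1), it is enough to treat one step of a chain that retains $e$. So suppose that $P$ is extended from $T(Q)$, that $\delta$ is positive on exactly one vertex of $Q$, and that $\delta(e)<0$. We must show that $P$ is extended from $T(Q\cap\{\delta\le0\})$.

For $\lambda<1$ close to $1$, Lemma~\ref{shrink} shows that $P$ is extended from $T(Q_\lambda)$. Also, $\delta$ is positive on one vertex of $Q_\lambda$ and strictly negative on all the others. We may apply Theorem~\ref{trunc} to $\R_+Q_\lambda$, since its freeness hypothesis holds by Proposition~\ref{line}. Thus $P$ is extended from $T(Q_\lambda\cap\{\delta\le0\})$, which is a subring of $T(Q\cap\{\delta\le0\})$.
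\end{proof}

\subsection{Projective modules over \texorpdfstring{$t$}{t}-toric rings}

\begin{thm}\label{main}
For every rational polyhedral cone $C$ containing $e$, every finitely generated projective $\tor DC$-module is free.
\end{thm}
\begin{proof}
Assume $(\mathrm F_n)$, let $\dim C=n+1$, and let $P$ be projective over $\tor DC$. By Proposition~\ref{line} we may assume that $C$ is pointed. We use Notation~\ref{polnot}.

Case 1: $e$ is a vertex of $\Pi$. The image $C'$ of $C$ under the projection $\La_\R\to\R^n$ along $e$ is then pointed; here we have replaced $\La$ by its intersection with the span of $C$. Choose a linear form $\ell:\Z^n\to\Z$ that is positive on $C'\sm\{0\}$. For a large integer $j$, the section $\sigma(b)=(j\ell(b),b)$ maps the generators of $C'$ into $C$. Thus $C_1=\R_+e+\sigma(C')$ is contained in $C$, and
\[
\tor D{C_1}\cong D[C'\cap\Z^n].
\]
Each vertex of $\Pi$ has the form $\sigma(b)+\beta e$ with $b\in C'$ and $\beta\in\R$, so $\Pi_\epsilon\inc C_1$ for small $\epsilon$. By Proposition~\ref{small}, $P$ is extended from $\tor D{C_1}$. It is free by Theorem~\ref{gub}.

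Case 2: $e$ is not a vertex of $\Pi$. Choose distinct rational points $m,m'\in\Pi$ such that $e$ lies strictly between them. Choose a rational linear form $\delta$ with $\delta(m)>0$ and $\delta(e)=0$, so that $\delta(m')<0$. Put
\[
B=\Pi\cap\{\delta=0\},\qquad Q=\conv\big(\{m\}\cup\tfrac12(B+m')\big),\qquad Q'=\conv(B\cup\{m'\}).
\]
These polytopes contain $e$ and lie in $\Pi$.

The cone $\R_+(Q-e)$ contains $m-e$ and $\frac12(m'-e)$, hence the line $\R(m-e)$, and hence also $B-e$. Any point of $\Pi$ is joined to one of $m,m'$ by a segment that meets $B$. It follows that $\Pi-e\inc\R_+(Q-e)$, and therefore $\Pi_\epsilon\inc Q$ for small $\epsilon$. By Proposition~\ref{small}, $P$ is extended from $T(Q)$.

The form $\delta$ is positive at $m$ and strictly negative at every other vertex of $Q$. By Theorem~\ref{trunc} and Proposition~\ref{line}, $P$ is extended from $T(Q\cap\{\delta\le0\})$. A point of $Q$ is a convex combination of $m$, $m'$, and a point of $B$. If $\delta\le0$ there, the term in $m$ can be combined with part of the term in $m'$ to give a multiple of $e\in B$. Hence $Q\cap\{\delta\le0\}\inc Q'$, and $P$ is extended from a projective $T(Q')$-module $P'$.

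Finally, $\R_+Q'=\R_+B+\R_+m'$. By Proposition~\ref{line}, $P'$ becomes free when we invert a $t$-monomial with nonzero exponent on the ray $\R_+m'$. Proposition~\ref{monic}, applied with a positive multiple of $-\delta$, shows that $P'$ is extended from $T(B)$. Since $\dim\R_+B\le n$, it is free by $(\mathrm F_n)$.
\end{proof}

\begin{cor}\label{toricBQ}
Every localization of a $t$-toric ring has {\rm(BQ)}.
\end{cor}
\begin{proof}
We have $\tor DC[s_1,\ldots,s_k]=\tor D{C\times\R_+^k}$. Apply Theorem~\ref{main} and Facts~\ref{facts}(b).
\end{proof}

\begin{examp}
Projective modules over $T_r[\us]$ are free for every $r$. The same holds over $\Z[x_1,\ldots,x_r,\us]/(x_1\cdots x_r-p)$ for every prime $p$.
\end{examp}

\section{The Bass-Quillen conjecture}\label{sec-bq}

Lindel passes from polynomial rings to smooth algebras by way of \'etale maps that do not change the residue field. We do the same, starting from $t$-toric rings. The work lies in finding such maps.

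\subsection{Background: Lindel's patching argument}
A local homomorphism $A\to B$ is {\it essentially \'etale} if $B$ is a localization of an \'etale $A$-algebra. An algebra is {\it ind-\'etale} if it is a filtered colimit of \'etale algebras. A homomorphism between ind-\'etale $A$-algebras is ind-\'etale \cite[Tag 097H]{Stacks}.

\begin{defn}
Let $(B,\m_B)$ be a local ring. A projective $B[\us]$-module $P$ is {\it free off the closed point} if $P_f$ is free for every $f\in\m_B$.
\end{defn}

\begin{rmk}\label{stage}
Since $P/(\us)P$ is free, Facts~\ref{facts}(a) shows that this holds if $P_\q$ is free for every prime $\q\ne\m_B$. In particular, it suffices to test generators $f$ of $\m_B$.

Suppose that $A\to B$ is local and ind-\'etale, with $A$ Noetherian. Then $B$ is a filtered colimit of essentially \'etale local $A$-algebras $B_i$, and $\m_{B_i}=\m_AB_i$. If $P$ is free off the closed point, then $P$ and its bases over $B_f[\us]$, for a finite set of generators $f$ of $\m_A$, are defined over some $B_i$. Thus $P$ comes from a projective $B_i[\us]$-module that is free off the closed point.
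\end{rmk}

\begin{lemma}[cf.\ \cite{Li81}]\label{lindel}
Let $A\to B$ be a local ind-\'etale homomorphism inducing an isomorphism of residue fields. Assume that $A$ is Noetherian and has {\rm(BQ)}. Then a projective $B[\us]$-module $P$ that is free off the closed point is free.
\end{lemma}
\begin{proof}
By Remark~\ref{stage} we may assume that $B$ is essentially \'etale. By the local structure of \'etale maps \cite[Tag 00UE]{Stacks}, $B$ is the localization of $A[z]/(g)$ at $(\m_A,z)$, where $h:=g(0)\in\m_A$ and $g'(0)$ is a unit. Then $hB=zB$, so $A/hA\cong B/hB$. Formal gluing along $h$ \cite[Tag 05ES]{Stacks} therefore applies to the flat map $A[\us]\to B[\us]$. Since $P_h$ is free, we may glue $P$ to a free $A_h[\us]$-module, and obtain an $A[\us]$-module $P_0$ with $B\otimes_AP_0\cong P$. By faithfully flat descent $P_0$ is finitely generated and projective. Hence it is free.
\end{proof}

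\subsection{Henselian rings over \texorpdfstring{$t$}{t}-toric rings}

\begin{notation}\label{strata}
Let $T=\tor VC$, where $e$ is in the interior of $C$. Then $T[1/t]$ is a Laurent polynomial ring over the fraction field $L$ of $V$. Let $\p$ be a prime of $T$ containing $t$. The $a\in C\cap\La$ with $\chi^a\notin\p$ are the lattice points of a face $G$ of $C$, and $e$ is not in the span of $G$. Let $\La_G$ be the group of lattice points in that span. Let $\p_G\inc\p$ be generated by the $t$-monomials with exponent outside $G$, so that $T/\p_G=K[G\cap\La]$.
\end{notation}

When $\p\neq\p_G$, we can remove a residue field extension by multiplying the $t$-monomials by suitable units.

\begin{lemma}\label{rechart}
Suppose that $\p\ne\p_G$, and let $T_\p\to B$ be an essentially \'etale local homomorphism. Assume that the residue field $\kappa$ of $B$ is infinite. Then there are a prime $\p'$ of $T$ and an essentially \'etale local homomorphism $T_{\p'}\to B$ inducing an isomorphism of residue fields.
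\end{lemma}
\begin{proof}
Inverting the $t$-monomials with exponent in $G$, we may assume that $\La_G\inc C$. Let $b_1,\ldots,b_k$ be a basis of $\La_G$, and put $w_i=\chi^{b_i}$. The ring $\overline B=B/\p_GB$ is a localization of an \'etale $K[w_1^{\pm1},\ldots,w_k^{\pm1}]$-algebra. Since $\p\ne\p_G$, the images $\overline w_i\in\kappa$ are algebraically dependent over $K$. We may assume that $\overline w_1$ is algebraic over $K_1=K(\overline w_2,\ldots,\overline w_k)$. Then $\kappa$ is finite over $K_1$, so $K_1$ is infinite.

Let $\kappa_s$ be the separable closure of $K_1$ in $\kappa$. Then $\kappa=\kappa_s(\overline w_1)$, since $\kappa$ is both separable and purely inseparable over this field. Choose a power $q$ of the characteristic exponent with $\overline w_1^{\,q}\in\kappa_s$. Since $e,b_1,\ldots,b_k$ are linearly independent, there is a linear form $\phi:\La\to\Z$ with
\[
\phi(e)=0,\qquad g:=\phi(b_1)>0,\qquad\phi(b_i)=0\text{ for }i\ge2.
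\]
There exists $c\in\kappa_s^\times$ such that $(c^g\overline w_1)^q$ generates $\kappa_s$ over $K_1$. Indeed, the condition that $c\neq0$ and that this element have distinct conjugates is Zariski open on the $K_1$-vector space $\kappa_s$. It is nonempty over an algebraic closure of $K_1$, where the conjugates of $c$ are independent coordinates, and $K_1$ is infinite. The field $K_1(c^g\overline w_1)$ now contains $\kappa_s$, hence $c$ and $\overline w_1$, so it equals $\kappa$.

Lift the minimal polynomial of $c$ over $K_1$ to a polynomial $f$ over the local ring of $K[w_2,\ldots,w_k]$ that $\overline B$ dominates. One step of Newton's method gives a unit $\lambda\in B$ lifting $c$ such that $f(\lambda)\in\m_{\overline B}^2$. Differentiating, we see that $d\lambda$ lies in the span of $dw_2,\ldots,dw_k$ in $\Omega_{\overline B/K}\otimes\kappa$. Hence $d(\lambda^gw_1),dw_2,\ldots,dw_k$ is a basis of this vector space.

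By Proposition~\ref{basics}(a) and the equality $\phi(e)=0$, there is a $V$-algebra map
\[
\rho:T\to B,\qquad\chi^a\mapsto\lambda^{\phi(a)}\chi^a.
\]
Let $\p'=\rho^{-1}(\m_B)$. Its residue field is $\kappa$. We have $\rho(\p_G)B=\p_GB$, so the calculation of differentials shows that $\rho$ is unramified. The ring $B$ is a domain, being local and essentially \'etale over a normal ring, and its fraction field has the same transcendence degree over $L$ as that of $T$. As this field is algebraic over the fraction field of $\rho(T)$, the map $\rho$ is injective. An injective unramified local homomorphism, essentially of finite type, from a normal Noetherian local domain is essentially \'etale \cite[Exp.\,I,\,Th.\,9.5]{SGA1}.
\end{proof}

\begin{thm}\label{hensel}
Let $T=\tor VC$, where $V$ is a DVR and $e$ is in the interior of $C$. Let $R$ be a Henselian local ring that is a filtered colimit of smooth $T$-algebras. Then for every $k$, every finitely generated projective $R[s_1,\ldots,s_k]$-module is free.
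\end{thm}
\begin{proof}
A projective $R[\us]$-module $P$ is defined over one of the smooth $T$-algebras. Since $R$ is Henselian, we may replace $R$ by the Henselization of a local ring of that algebra. Locally, the algebra is \'etale over some $T[y_1,\ldots,y_d]$. Adding $1$ to $y_i$ if necessary, we may assume that all $y_i$ are units in $R$. Replace $T$ by $T[y_1^{\pm1},\ldots,y_d^{\pm1}]=\tor V{C\times\R^d}$.

Now $R$ is Noetherian and ind-\'etale over $T$. Its maximal ideal lies over a prime $\p_0$ of $T$, and its residue field $\kappa_0$ is finite and separable over that of $\p_0$. If $t\in\p_0$ and $\kappa_0$ is a finite field, Hensel's lemma gives a map to $R$ from a finite unramified extension of $V$ with residue field $\kappa_0$. Replacing $V$ by this extension, we may assume in that situation that $\p_0$ has residue field $\kappa_0$.

We show that $P_\q$ is free for every prime $\q$ of $R$, by induction on the height of $\q$. If $t\notin\q$, then $R_\q$ is a filtered colimit of smooth $L$-algebras, and we apply Facts~\ref{facts}(c),(d). Assume that $t\in\q$. Let $\p$ be the prime of $T$ under $\q$, and use Notation~\ref{strata}. By induction and Remark~\ref{stage}, the $R_\q[\us]$-module $P_\q$ is free off the closed point. There are three cases.

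Case 1: the residue field of $\p$ is finite. Then $\p$ is maximal, so $\p=\p_0$ and $\q$ is the maximal ideal of $R$. We have arranged that $T_\p\to R$ does not change the residue field. Apply Corollary~\ref{toricBQ} and Lemma~\ref{lindel}.

Case 2: the residue field of $\p$ is infinite and $\p\ne\p_G$. By Remark~\ref{stage}, $P_\q$ comes from a projective $B[\us]$-module that is free off the closed point, where $B$ is essentially \'etale over $T_\p$. That module is free by Lemma~\ref{rechart}, Corollary~\ref{toricBQ}, and Lemma~\ref{lindel}.

Case 3: $\p=\p_G$. The subring $T_0=V[G\cap\La]$ of $T$ satisfies $T_0/tT_0=T/\p_G$. In particular, $\p_0\cap T_0$ has the same residue field as $\p_0$. Choose an essentially \'etale local extension of $(T_0)_{\p_0\cap T_0}$ with residue field $\kappa_0$, and let $W$ be its Henselization. Since $R$ is Henselian, there is a local $T_0$-algebra map $W\to R$ that is the identity on $\kappa_0$. The induced map
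\[
W/tW\longrightarrow R/\p_GR
\]
is an isomorphism, because both sides are Henselian local ind-\'etale $K[G\cap\La]$-algebras with the same residue field \cite[Tag 08HT]{Stacks}. These rings are normal and local, hence domains. The prime $\q$ lies over $\p_G$, so it is minimal over $\p_GR$, and thus $\q=\p_GR$. It follows that $E=W_{tW}$ is a DVR with uniformizer $t$, and that $E\to R_\q$ is a local map inducing an isomorphism of residue fields.

The $t$-monomials with exponent in $G$ are units in $E$. Therefore
\[
T':=E\otimes_{T_0}T=E\otimes_{V[\La_G]}\tor V{C+\R\La_G}
\]
is a $t'$-toric ring over a DVR, by Lemma~\ref{change}. Both $T'$ and $R_\q$ are ind-\'etale over $T$. Hence $R_\q$ is ind-\'etale over the local ring of $T'$ that it dominates, and these two rings have the same residue field. Corollary~\ref{toricBQ} and Lemma~\ref{lindel} show once more that $P_\q$ is free.
\end{proof}

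\begin{examp}
Let $Y$ be a strictly semistable scheme over any DVR $V$, so that $Y$ is covered by open sets that are smooth over rings $T_r$ as in Example~\ref{running}. By Theorem~\ref{hensel}, the Henselization of every local ring of $Y$ has (BQ). Consequently every vector bundle on $\mathbb A^k_Y$ becomes trivial after pullback along some Nisnevich covering of $Y$.
\end{examp}

\subsection{Ramified regular local rings}
A homomorphism of Noetherian rings is {\it regular} if it is flat with geometrically regular fibers. By Popescu's theorem \cite[Tag 07GC]{Stacks}, a regular homomorphism is a filtered colimit of smooth ones. By a theorem of Andr\'e \cite{And74}, a flat local homomorphism of Noetherian local rings with excellent source and geometrically regular closed fiber is regular.

\begin{thm}\label{regular}
The Bass-Quillen conjecture holds for the following regular local rings, and for all their localizations.
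\begin{enumerate}[label=(\arabic*)]
\item Every Henselian regular local ring of mixed characteristic $p$ in which $p=ux_1^{a_1}\cdots x_r^{a_r}$, where $u$ is a unit, $x_1,\ldots,x_r$ is part of a regular system of parameters, and some $a_i$ is prime to $p$.
\item $V[[x_1,\ldots,x_n]]/(x_1^{a_1}\cdots x_n^{a_n}-t)$, where $V$ is a complete DVR and the $a_i\in\N$ are not all zero.
\end{enumerate}
\end{thm}
\begin{proof}
Call the ring $(R,\m)$. By Facts~\ref{facts}(b), it is enough to show that $R$ has (BQ).

(1) We may assume that all $a_i$ are positive and that $p\nmid a_1$. Let $R'$ be the Henselization of $R[\lambda]$ at $(\m,\lambda-1)$. Since $R$ is Henselian, it is a retract of $R'$, so it suffices to treat $R'$. Take $V=\Z_{(p)}$, $t=p$, $\La=\Z^{r+1}$, $C=\R\times\R_+^r$, and $e=(1,a_1,\ldots,a_r)$, which is primitive and interior. Then
\[
T=\tor VC=\Z_{(p)}[w^{\pm1},X_1,\ldots,X_r]/(wX_1^{a_1}\cdots X_r^{a_r}-p).
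\]
Map $T$ to $R'$ by $w\mapsto u\lambda^{-a_1}$, $X_1\mapsto\lambda x_1$, and $X_i\mapsto x_i$ for $i\ge2$. Let $\p$ be the prime under the maximal ideal of $R'$, and put $\overline R=R/(x_1,\ldots,x_r)$. Modulo $(X_1,\ldots,X_r)$, our map is the composite
\[
\F_p[w^{\pm1}]\longrightarrow\overline R[w^{\pm1}]\longrightarrow\overline R[\lambda^{\pm1}]\longrightarrow R'/(x_1,\ldots,x_r).
\]
The first arrow is regular because $\overline R$ is regular and $\F_p$ is perfect. The second is \'etale because $p\nmid a_1$, and the third is ind-\'etale. So the composite is regular. The sequence $X_1,\ldots,X_r$ is regular on both $T_\p$ and $R'$, and the local criterion for flatness shows that $T_\p\to R'$ is flat. Its closed fiber is a fiber of the composite above. By the theorems of Andr\'e and Popescu, $R'$ is a filtered colimit of smooth $T$-algebras. Apply Theorem~\ref{hensel}.

(2) Suppose that $a_1,\ldots,a_r$ are the nonzero exponents, and let $g$ be their greatest common divisor. Then $V'=V[t']/(t'^g-t)$ is a complete DVR, and
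\[
T=V[x_1,\ldots,x_r]/(x_1^{a_1}\cdots x_r^{a_r}-t)
\]
is the $t'$-toric ring over $V'$ of the cone $\R_+^r$, with the interior vector $e=(a_1/g,\ldots,a_r/g)$. The ring $R$ is the completion of a local ring of the excellent ring $T[x_{r+1},\ldots,x_n]$, so $T\to R$ is regular. Apply Popescu's theorem and Theorem~\ref{hensel}.
\end{proof}

\begin{rmk}\label{limits}
The essential use of the Henselian hypothesis is in Case 3 of the proof of Theorem~\ref{hensel}. There it supplies a DVR inside $R_\q$ with the same residue field. A Zariski local ring of a semistable scheme need not contain one, and we do not know whether all such rings have (BQ). The hypothesis that $p$ is a monomial is what makes the subrings $T(Q)$ exist for arbitrarily small $Q$. Our argument does not apply to $V[[x_1,\ldots,x_n]]/(f-t)$ for a general power series $f$ of order at least two.
\end{rmk}

\end{document}
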